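\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Cdim}{Cdim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{Subgroups of hyperbolic groups of conformal dimension less than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Consider a hyperbolic group whose boundary has conformal dimension less than two. We prove that every finitely generated subgroup is quasiconvex, and that the rank of a subgroup is comparable to the volume of its core. If the group is torsion-free and one-ended, it follows that it is either a surface group or has a one-ended quasiconvex subgroup of infinite index. We also prove an analogue, in an arbitrary hyperbolic group, of a theorem of Bishop and Jones: a finitely generated subgroup whose limit set has conformal dimension less than two is quasiconvex.
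\end{abstract}

Little is known about which finitely generated groups, apart from free ones, occur inside a general hyperbolic group, or about how they are embedded. Two well-known questions, which go back to Gromov \cite{gromov,bestvina}, ask for one-ended subgroups.

\begin{question}\label{q: surface}
Must a one-ended hyperbolic group contain the fundamental group of a closed hyperbolic surface?
\end{question}

\begin{question}\label{q: one-ended}
Must a one-ended hyperbolic group either be virtually a surface group or contain a finitely generated, one-ended subgroup of infinite index?
\end{question}

Kahn and Markovic answered both questions for closed hyperbolic 3-manifold groups \cite{km}. For graphs of free groups with cyclic edge groups, Wilton answered Question \ref{q: one-ended} in \cite{wilton11} and Question \ref{q: surface} in \cite{wilton18}. He later answered Question \ref{q: one-ended} for cubulated hyperbolic groups \cite{wilton24}. Each of these theorems starts from extra structure: a manifold, a splitting or a cube complex. Here we assume only a bound on a quasi-isometry invariant.

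A metric space has \emph{Assouad dimension} less than two if there are constants $A$ and $Q<2$ such that, for $\rho\leq R$, every ball of radius $R$ is covered by at most $A(R/\rho)^Q$ balls of radius $\rho$. The \emph{conformal dimension} $\Cdim$ of a metric space is the infimum of the Assouad dimensions of the metrics quasisymmetrically equivalent to the given one. We apply this to the boundary of a hyperbolic group, and to its closed subsets, with a visual metric. For the boundary of a non-elementary hyperbolic group it agrees with the usual Ahlfors regular conformal dimension \cite{heinonen,mt}.

The one-ended groups of \cite{wilton11} have conformal dimension one \cite{cm}, and closed hyperbolic 3-manifold groups have conformal dimension two. Many groups lie in between, including convex cocompact Kleinian groups with Sierpi\'nski carpet limit set and lattices in infinitely many Fuchsian buildings \cite{bourdon97}. Ha\"issinsky proved that the groups in this range with planar boundary are virtually Kleinian \cite{haissinsky}. We know of no comparable description of the others.

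Our main theorem says that, throughout this range, subgroups behave much as they do in a free group. The rank of a subgroup of a free group is comparable to the number of branch vertices of its Stallings core. That number has the following analogue.

\begin{definition}
Let $\Gamma$ be a non-elementary hyperbolic group. Fix a Cayley graph and a sufficiently large constant $L$. A vertex is a \emph{centre} of a triple of boundary points if their three Gromov products at that vertex are at most $L$. The \emph{volume} $\vol(H)$ of a subgroup $H$ is the number of $H$-orbits of centres of triples in its limit set $\Lambda H$.
\end{definition}

We write $\rk(H)$ for the least number of generators of $H$.

\begin{theorem}\label{t: main}
Let $\Gamma$ be a non-elementary hyperbolic group with $\Cdim\partial\Gamma<2$. Then every finitely generated subgroup of $\Gamma$ is quasiconvex. Furthermore, there is a constant $C$ such that
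\[
C^{-1}\vol(H)\leq \rk(H)\leq C\vol(H)
\]
for every non-elementary subgroup $H$ of $\Gamma$.
\end{theorem}

The strict inequality is necessary, as the fibre of a closed hyperbolic 3-manifold that fibres over the circle is not quasiconvex. The theorem implies that $\Gamma$ is coherent, and that the same conclusions hold for every group quasi-isometric to $\Gamma$. Bounds of this kind were previously obtained from curvature conditions on a given 2-complex, by McCammond--Wise \cite{mw}, Mart\'inez-Pedroza--Wise \cite{mpw} and Louder--Wilton \cite{lw}.

One consequence is an inequality of Hanna Neumann type. For graphs of free groups with cyclic edge groups, compare \cite{fm}.

\begin{corollary}
If $\Gamma$ is as in Theorem \ref{t: main} then there is a constant $C$ such that
\[
\rk(H\cap K)\leq C\rk(H)\rk(K)
\]
for all non-trivial finitely generated subgroups $H$ and $K$.
\end{corollary}
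\begin{proof}
The elementary subgroups of $\Gamma$ have bounded rank, so assume that $H\cap K$ is non-elementary. A centre for $H\cap K$ is a centre for both $H$ and $K$. As $\Gamma$ acts freely on vertices, its $(H\cap K)$-orbit is determined by its $H$-orbit and its $K$-orbit. Hence $\vol(H\cap K)\leq\vol(H)\vol(K)$.
\end{proof}

In the torsion-free case we obtain quasiconvex splittings, and with them an answer to Question \ref{q: one-ended}.

\begin{theorem}\label{t: one-ended}
Let $\Gamma$ be a torsion-free hyperbolic group with $\Cdim\partial\Gamma<2$. Every non-trivial finitely generated subgroup of $\Gamma$ is an HNN extension whose vertex and edge groups are quasiconvex. If $\Gamma$ is one-ended then either it is the fundamental group of a closed surface or it has a one-ended quasiconvex subgroup of infinite index.
\end{theorem}

The existence of a splitting comes from a vanishing theorem of Bourdon \cite{bourdon16}, and the last assertion relies on \cite{wise} and \cite{wilton24}. The new ingredient is quasiconvexity.

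In fact, quasiconvexity only requires a hypothesis on the limit set of the subgroup. Bishop and Jones proved that a finitely generated subgroup of $\mathrm{PSL}_2(\mathbb{C})$ is geometrically finite if it is discrete and its limit set has Hausdorff dimension less than two \cite{bj}. The following analogue holds in every hyperbolic group.

\begin{theorem}\label{t: limit set}
Let $H$ be a finitely generated subgroup of a hyperbolic group. If $\Cdim\Lambda H<2$ then $H$ is quasiconvex.
\end{theorem}

The proof starts from an observation of Bourdon and Pajot \cite{bp}: in dimension less than two, a Lipschitz function on the boundary extends to a function with square-summable gradient. So the first $\ell^2$-Betti number is positive, which by theorems of L\"uck and Gaboriau rules out infinite, finitely generated normal subgroups of infinite index \cite{lueck,gaboriau}. We use a local version of this argument. To each centre we attach such a function, together with a flow that detects it. If $H$ has $m$ generators then the restrictions of these functions to an orbit span a module of von Neumann dimension at most $m$. The flows show that each orbit of centres contributes a definite amount to this dimension, however far it lies from the given orbit.

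These results do not settle Questions \ref{q: surface} and \ref{q: one-ended}. We construct no surface subgroups, and we do not address either question in conformal dimension two or more. Below two, they suggest the following problem.

\begin{question}
Is every hyperbolic group of conformal dimension less than two virtually special?
\end{question}

In the torsion-free case, Theorem \ref{t: one-ended} allows one to split repeatedly over quasiconvex subgroups. By \cite{wise}, it would suffice to show that this process can be made to stop.

\section{Centres}

Throughout, $Y$ is a connected $\delta$-hyperbolic graph of valence at most $\Delta$, and $|x-y|$ is the distance between vertices. We recall some standard facts \cite[Chapter III.H]{bh}. After enlarging $\delta$, Gromov products of points of $Y\cup\partial Y$ satisfy
\begin{equation}\label{e: hyperbolic}
(p|r)_x\geq\min\{(p|q)_x,(q|r)_x\}-\delta,
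\end{equation}
and geodesics from $x$ to $p$ and to $q$ stay $\delta$-close until time $(p|q)_x$. The effect of changing the base vertex is
\begin{equation}\label{e: base}
(p|q)_x=|x-y|+(p|q)_y-(x|p)_y-(x|q)_y+O(\delta).
\end{equation}
There is $a>1$ and, for each vertex $x$, a visual metric $v_x$ on $\partial Y$ with $v_x(\xi,\eta)\asymp a^{-(\xi|\eta)_x}$. Here $a$ and the implied constants depend only on $\delta$.

A vertex is an \emph{$M$-centre} of a triple in $Y\cup\partial Y$ if the three Gromov products at that vertex are at most $M$. Any two $M$-centres of a triple are at distance $O(M+\delta)$. Fix $L$ large enough that every triple of distinct boundary points has an $L$-centre. For $\Lambda\subseteq\partial Y$, let $Z(\Lambda)$ be the set of $L$-centres of triples in $\Lambda$. We call $Y$ \emph{branching} if every vertex lies in $Z(\partial Y)$. A Cayley graph of a non-elementary hyperbolic group is branching when $L$ is large, and this is how $L$ is chosen in the definition of volume.

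\begin{lemma}\label{l: third direction}
Let $y$ be an $M$-centre of a triple $T\subseteq\partial Y$, and let $x$ be a vertex.
\begin{enumerate}
\item There are $\xi,\zeta\in T$ such that $y$ is an $(M+\delta)$-centre of $\{x,\xi,\zeta\}$.
\item If $y$ lies on a geodesic ray from $x$ to $\xi\in\partial Y$ then some $\eta\in T$ satisfies $(\xi|\eta)_x=|x-y|+O(M+\delta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{e: hyperbolic}, for any point $p$ at most one $\eta\in T$ has $(p|\eta)_y>M+\delta$. Taking $p=x$ gives the first statement. Taking $p=x$ and $p=\xi$ gives a point $\eta\in T$ with $(x|\eta)_y$ and $(\xi|\eta)_y$ both at most $M+\delta$. The second statement then follows from \eqref{e: base}.
\end{proof}

The upper bound in Theorem \ref{t: main} holds without any hypothesis on dimension.

\begin{lemma}\label{l: upper bound}
Suppose that $H$ acts on $Y$, freely on vertices, and preserves a set $\Lambda\subseteq\partial Y$ with at least three points. Then $\rk(H)\leq C\cdot\#(Z(\Lambda)/H)$, where $C$ depends only on $\delta$, $\Delta$ and $L$.
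\end{lemma}
\begin{proof}
Let $Z=Z(\Lambda)$. Call distinct $x,y\in Z$ \emph{neighbours} if no $z\in Z$ has both $|x-z|<|x-y|$ and $|z-y|<|x-y|$. By induction on distance, this makes $Z$ the vertex set of a connected graph. Since $H$ acts on it freely on vertices, it suffices to bound its valence.

Let $R$ be a large integer, depending on $\delta$ and $L$. Suppose that $y$ and $y'$ are neighbours of $x$ with $|x-y|\leq|x-y'|$ and $m=(y|y')_x>R$. We claim that $|x-y|-m\leq R$.

If not, let $q$ be the vertex at distance $\lfloor m\rfloor$ from $x$ on a geodesic to $y$. It is an $O(1)$-centre of $\{x,y,y'\}$, at distance at least $R$ from each of them. For each $p\in\{x,y,y'\}$, Lemma \ref{l: third direction} gives $\xi_p\in\Lambda$ with $(q|\xi_p)_p=O(1)$, and so $(p|\xi_p)_q\geq R-O(1)$. For large $R$, it follows from \eqref{e: hyperbolic} that $q$ is an $O(1)$-centre of the three points $\xi_p$. Hence $q$ is within $O(1)$ of some $z\in Z$. But $z$ is then at distance less than $|x-y|$ from both $x$ and $y$, a contradiction.

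By the claim,
\[
|y-y'|=|x-y|+|x-y'|-2m<|x-y'|.
\]
Since $y'$ is a neighbour of $x$, this forces $|x-y|=|x-y'|$, and so $|y-y'|\leq 2R$. Thus the neighbours of $x$ reached by geodesics through a given vertex at distance $R+1$ from $x$ all lie in a ball of radius $2R$. This bounds the valence.
\end{proof}

Now let $H$ be a non-elementary subgroup of a hyperbolic group with Cayley graph $X$. Consider the union of the geodesic lines with both endpoints in $\Lambda H$. There is a constant $K$ such that every geodesic between two points of this union stays within $K$ of it. The \emph{hull} of $H$ is the subgraph $Y$ spanned by the vertices within $K$ of the union. Distances in $Y$ and $X$ differ by at most $4K$. Therefore $Y$ is hyperbolic, $\partial Y=\Lambda H$, and visual metrics on $\partial X$ restrict to visual metrics on $\partial Y$.

\begin{lemma}\label{l: hull}
If $H$ is finitely generated then its hull is branching, for some $L$.
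\end{lemma}
\begin{proof}
Every vertex $y$ of $Y$ is within $K$ of a line. Its endpoints $\xi^\pm$ satisfy $v_y(\xi^-,\xi^+)\geq\kappa$, where $\kappa>0$ is independent of $y$. Suppose that $\xi^-$ is joined to $\xi^+$ by a finite chain in $\Lambda H$ whose steps have $v_y$-length at most $\kappa/4$. The first term at distance at least $\kappa/4$ from $\xi^-$ is at distance at least $\kappa/2$ from $\xi^+$. So $y$ is an $O(1)$-centre of a triple in $\Lambda H$.

Fix a vertex $o$ of $Y$. As $H$ is finitely generated, there is $\lambda$ such that any two points of $Ho$ are joined by a sequence in $Ho$ with steps of length at most $\lambda$. Let $D=\dist(y,Ho)$, and choose such a sequence $z_0,\ldots,z_k$ with $(z_0|\xi^-)_y\geq D$ and $(z_k|\xi^+)_y\geq D$. Each $z_j$ is close to a line, one of whose endpoints $\eta_j$ satisfies $(z_j|\eta_j)_y\geq D-O(1)$. Also $(z_j|z_{j+1})_y\geq D-\lambda$. By \eqref{e: hyperbolic}, consecutive terms of $\xi^-,\eta_0,\ldots,\eta_k,\xi^+$ have Gromov product at least $D-\lambda-O(1)$ at $y$. So we have the required chain as soon as $D$ exceeds some constant $D_0$.

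The remaining vertices are within $D_0$ of $Ho$. They are uniformly centres, because $o$ is an $M$-centre of a triple in $\Lambda H$ for some $M$.
\end{proof}

\section{Functions and flows}\label{s: functions}

In this section and the next, $Y$ is branching and has a base vertex $o$. We write $\|z\|=|z-o|$. We are also given a metric $d$ on $\partial Y$ of Assouad dimension less than two, with constants $A$ and $Q$, that is quasisymmetrically equivalent to $v_o$. That is, there is a homeomorphism $\phi$ of $[0,\infty)$ such that
\begin{equation}\label{e: qs}
\frac{d(\xi,\eta)}{d(\xi,\zeta)}\leq\phi\left(\fr{v_o(\xi,\eta)}{v_o(\xi,\zeta)}\right).
\end{equation}
By Lemma \ref{l: third direction}(2), $(\partial Y,v_o)$ is uniformly perfect. So we may assume that $\phi(t)$ is a constant multiple of $\max\{t^\beta,t^{1/\beta}\}$ for some $\beta\in(0,1]$ \cite[Theorem 11.3]{heinonen}. Unless we say otherwise, the constants implied by $O(\cdot)$, $\lesssim$ and $\asymp$ depend only on $\delta$, $\Delta$, $L$, $A$, $Q$ and $\phi$.

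Let $\Lambda$ be a non-empty closed subset of $\partial Y$ without isolated points, and let $Z=Z(\Lambda)$. Our aim is to attach a function and a flow to each vertex of $Z$.

For each vertex $z$ of $Y$, choose $\xi_z,\zeta_z\in\partial Y$ so that $z$ is an $(L+\delta)$-centre of $\{o,\xi_z,\zeta_z\}$. If $z\in Z$, choose them in $\Lambda$. Then $z$ is within $O(1)$ of the rays from $o$ to these points, and $v_o(\xi_z,\zeta_z)\asymp a^{-\|z\|}$. Set
\[
r(z)=d(\xi_z,\zeta_z).
\]
If $|z-z'|=O(1)$ then $v_o(\xi_z,\xi_{z'})\lesssim a^{-\|z\|}$, so \eqref{e: qs} gives
\begin{equation}\label{e: adjacent}
d(\xi_z,\xi_{z'})\lesssim r(z).
\end{equation}
The hypothesis on dimension enters through the next lemma.

\begin{lemma}\label{l: squares}
There is $\alpha>0$, depending only on $\delta$, $\beta$ and $Q$, with the following property. Given $M\geq1$, a vertex $x$ and an integer $s\geq0$, let $N(x,s)$ be the set of vertices $z$ with $\|z\|=\|x\|+s$ and $d(\xi_x,\xi_z)\leq Mr(x)$. Then $|x-z|=s+O(1)$ for every $z\in N(x,s)$, and
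\[
\sum_{z\in N(x,s)}r(z)^2\lesssim 2^{-\alpha s}r(x)^2.
\]
The implied constants here also depend on $M$.
\end{lemma}
\begin{proof}
Let $z\in N(x,s)$. If $v_o(\xi_x,\zeta_x)/v_o(\xi_x,\xi_z)$ were very small then \eqref{e: qs} would give $r(x)<d(\xi_x,\xi_z)/M$. So $v_o(\xi_x,\xi_z)\lesssim a^{-\|x\|}$. Hence both $x$ and $z$ are within $O(1)$ of a ray from $o$ to $\xi_z$, which proves the first assertion.

One point $p$ of $\{\xi_x,\zeta_x\}$ satisfies $v_o(\xi_z,p)\gtrsim a^{-\|x\|}$. Since $d(\xi_z,p)\lesssim r(x)$, applying \eqref{e: qs} to $\xi_z,\zeta_z,p$ gives $r(z)\lesssim a^{-\beta s}r(x)$.

Now fix $\rho\lesssim r(x)$, and count the vertices $z\in N(x,s)$ with $\rho/2<r(z)\leq\rho$. Suppose that two of them, $z$ and $z'$, have $\xi_z$ and $\xi_{z'}$ in one $d$-ball of radius $\rho$. Then $d(\xi_z,\xi_{z'})\leq4r(z)$, so $|z-z'|=O(1)$ by the first assertion. By the covering hypothesis, there are therefore $O((r(x)/\rho)^Q)$ such vertices. Their contribution to the sum is $O((\rho/r(x))^{2-Q}r(x)^2)$. Summing over dyadic $\rho\lesssim a^{-\beta s}r(x)$ gives the result, with $2^{\alpha}=a^{\beta(2-Q)}$.
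\end{proof}

Let $E$ be the set of oriented edges of $Y$. Distances to an edge are measured to its initial vertex. For a function $f$ on vertices and an edge $e$ from $z$ to $z'$, write $\nabla f(e)=f(z')-f(z)$. The following construction localises that of \cite{bp}.

\begin{lemma}\label{l: functions}
There is a constant $\rho_0\asymp1$ such that, for every $x\in Z$, there is a function $f_x$ from the vertices of $Y$ to $[0,1]$ with the following properties.
\begin{enumerate}
\item For all $s\geq0$, we have $\sum_{|e-x|\geq s}\nabla f_x(e)^2\lesssim2^{-\alpha s}$.
\item Let $\eta\in\partial Y$. As $z\to\eta$, the value $f_x(z)$ tends to $1$ if $v_x(\xi_x,\eta)\leq\rho_0$, and to $0$ if $v_x(\zeta_x,\eta)\leq\rho_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $u:\partial Y\to[0,1]$ be $3/r(x)$-Lipschitz for $d$, equal to $1$ where $d(\xi_x,\cdot)\leq r(x)/3$ and to $0$ where $d(\xi_x,\cdot)\geq2r(x)/3$. Set $f_x(z)=u(\xi_z)$ if $\|z\|\geq\|x\|$, and $f_x(z)=0$ otherwise.

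If $\nabla f_x(e)\neq0$ then some endpoint $z$ of $e$ lies in $N(x,s)$ for some $s$, with $M=1$. If the other endpoint $z'$ has $\|z'\|\geq\|x\|$ then $|\nabla f_x(e)|\lesssim r(z)/r(x)$ by \eqref{e: adjacent}. Otherwise $s=0$, and $e$ is one of boundedly many edges near $x$. So the first property follows from Lemma \ref{l: squares}.

As $z\to\eta$ we have $\xi_z\to\eta$, and so $f_x(z)\to u(\eta)$. If $(\xi_x|\eta)_x$ is large then $(o|\eta)_x=O(1)$ by \eqref{e: hyperbolic}, and then \eqref{e: base} gives $v_o(\xi_x,\eta)\lesssim a^{-\|x\|}v_x(\xi_x,\eta)$. By \eqref{e: qs}, for a small enough constant $\rho_0$ the inequality $v_x(\xi_x,\eta)\leq\rho_0$ implies that $d(\xi_x,\eta)\leq r(x)/3$. The same holds with $\zeta_x$ in place of $\xi_x$. This proves the second property.
\end{proof}

The flows come from random rays. A ray may travel for a long time without having the chance to branch, so we discount edges that are far from $Z$. To this end, define
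\[
\omega(e)=2^{\alpha\dist(e,Z)/2}.
\]

\begin{lemma}\label{l: flows}
Let $x\in Z$ and $\xi\in\Lambda$. There is a probability measure on the geodesic rays from $x$ to points $\eta\in\Lambda$ with $v_x(\xi,\eta)\leq\rho_0$, such that the probability $p(e)$ of traversing $e$ satisfies
\[
\sum_{e\in E}p(e)^2/\omega(e)\lesssim1.
\]
\end{lemma}
\begin{proof}
Write $v=v_x$. For each finite binary word $w$ we define a closed $v$-ball $B_w$, of radius $\rho_w$, about a point $\eta_w\in\Lambda$. For the empty word, take the ball of radius $\rho_0$ about $\xi$. Given $B_w$, let
\[
\sigma_w=\max\{v(\eta_w,\eta)\mid\eta\in\Lambda,\ v(\eta_w,\eta)\leq\rho_w/2\},
\]
which is positive because $\eta_w$ is not isolated. Let $\eta_{w0}=\eta_w$, let $\eta_{w1}$ realise the maximum, and let $\rho_{w0}=\rho_{w1}=\sigma_w/4$. The balls $B_{w0}$ and $B_{w1}$ lie in $B_w$, have radius at most $\rho_w/8$, and are separated by at least twice their radius.

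These balls define a Cantor set in $\Lambda$, which carries a probability measure giving mass $2^{-|w|}$ to $B_w$. The endpoint map on the space of geodesic rays from $x$ is a continuous surjection of compact metrisable spaces, so this measure lifts to a measure on rays.

Let $\gamma$ be a ray from $x$ to a point $\eta$ of the Cantor set, and let $e_t$ be its edge starting at $\gamma(t)$. The sum in the statement is the expected value of $\sum_tp(e_t)/\omega(e_t)$, so it suffices to bound the latter. Let $w_k$ be the word of length $k$ with $\eta\in B_{w_k}$, and define $T_k$ by $a^{-T_k}=\rho_{w_k}$. The terms with $t<T_0$ contribute $O(1)$. Consider $t\in[T_k,T_{k+1}]$.

Every ray from $x$ through $e_t$ ends within $O(\rho_{w_k})$ of $\eta$. By the separation of the balls and the decay of their radii, those that end in the Cantor set end in $B_{w_j}$, for some $j\geq k-O(1)$. Hence $p(e_t)\lesssim2^{-k}$.

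Next, let $w=w_k$. Since $v(\eta,\eta_w)\leq5\sigma_w/4$, the definition of $\sigma_w$ shows that no $\eta'\in\Lambda$ satisfies
\[
3\sigma_w<v(\eta,\eta')\leq\rho_w/4.
\]
On the other hand, if $s=\dist(e_t,Z)$ then Lemma \ref{l: third direction}(2) provides $\eta'\in\Lambda$ with $(\eta|\eta')_x=t+O(s+1)$. As $\rho_w=a^{-T_k}$ and $\sigma_w=4a^{-T_{k+1}}$, it follows that
\[
\min\{t-T_k,\,T_{k+1}-t\}\lesssim s+1.
\]
So the sum of $1/\omega(e_t)$ over $t\in[T_k,T_{k+1}]$ is $O(1)$. Therefore
\[
\sum_tp(e_t)/\omega(e_t)\lesssim\sum_{k\geq0}2^{-k}.\qedhere
\]
\end{proof}

For $x\in Z$, let $\mu_x^+$ and $\mu_x^-$ be the measures that Lemma \ref{l: flows} provides for $\xi_x$ and $\zeta_x$ respectively. Let $\theta_x=p^+-p^-$ be the difference of the corresponding functions on edges. For any function $F$ on vertices and any integer $t\geq 0$,
\begin{equation}\label{e: telescope}
\sum_{|e-x|<t}\theta_x(e)\nabla F(e)=\int F(\gamma(t))\,d\mu_x^+(\gamma)-\int F(\gamma(t))\,d\mu_x^-(\gamma).
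\end{equation}
Since $\omega(e)\leq2^{\alpha|e-x|/2}$, the last two lemmas give a constant $C_1=O(1)$ such that, for all $s\geq0$,
\begin{equation}\label{e: energy}
\sum_{e\in E}\theta_x(e)^2/\omega(e)\leq C_1,\qquad
\sum_{|e-x|\geq s}\omega(e)\nabla f_x(e)^2\leq C_12^{-\alpha s/2}.
\end{equation}
In particular, the pairing of $\theta_x$ with $\nabla f_x$ converges absolutely. By \eqref{e: telescope} and Lemma \ref{l: functions}(2),
\begin{equation}\label{e: pairing}
\sum_{e\in E}\theta_x(e)\nabla f_x(e)=1.
\end{equation}

\section{Counting dimensions}

In this section we prove the lower bound on rank. We keep the hypotheses on $Y$ from Section \ref{s: functions}.

\begin{theorem}\label{t: lower bound}
Let $H$ be a group with $m$ generators that acts on $Y$, freely on vertices. If its limit set $\Lambda$ has at least three points then $\#(Z(\Lambda)/H)\lesssim m$.
\end{theorem}

Such a limit set has no isolated points, so Section \ref{s: functions} applies. Let $x_1,\ldots,x_n\in Z$ lie in distinct orbits, and let $S=\bigcup_iHx_i$. We must show that $n\lesssim m$.

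Take $f_{x_i}$, $\mu^\pm_{x_i}$ and $\theta_{x_i}$ as above, and redefine the corresponding objects at $hx_i$ to be their translates by $h$. Since $\Lambda$ and $\omega$ are invariant, Lemma \ref{l: functions}(1) and \eqref{e: telescope}--\eqref{e: pairing} hold for every $x\in S$.

Let $E_0$ be a set of orbit representatives for $E$. As $H$ acts freely on both $S$ and $E$, any invariant function $g$ on $S\times E$ satisfies the mass transport identity
\begin{equation}\label{e: transport}
\sum_{i=1}^n\sum_{e\in E}g(x_i,e)=\sum_{e\in E_0}\sum_{x\in S}g(x,e),
\end{equation}
provided that $g\geq0$ or that one side converges absolutely.

We work in the real Hilbert space $\ell^2(S)$, with standard basis $\{\mathbf{1}_x\}$. For each edge $e$, define
\[
b_e(x)=\nabla f_x(e),\qquad t_e(x)=\theta_x(e).
\]
By \eqref{e: energy} and \eqref{e: transport}, these vectors lie in $\ell^2(S)$, and
\begin{equation}\label{e: columns}
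\sum_{e\in E_0}\|t_e\|^2/\omega(e)\leq C_1n,\qquad\sum_{e\in E_0}\omega(e)\|b_e\|^2\leq C_1n.
\end{equation}
For a vertex $z$, let $b(z)\in\ell^2(S)$ be the sum of the vectors $b_e$ along a path from $o$ to $z$. Its value at $x$ is $f_x(z)-f_x(o)$, so it does not depend on the path. Let $W$ be the closed span of the vectors $b(ho)$ for $h\in H$, and let $P$ be the orthogonal projection to $W$.

The identity $b(gho)=b(go)+g\cdot b(ho)$ shows that $W$ is invariant, and that it is the closed span of the translates of $m$ vectors, one for each generator. A Hilbert $H$-module generated by one vector embeds in $\ell^2(H)$, so the von Neumann dimension of $W$ is at most $m$ (see \cite{lueck}). By the definition of this dimension,
\begin{equation}\label{e: dimension}
\sum_{i=1}^n\|P\mathbf{1}_{x_i}\|^2\leq m.
\end{equation}

We do not yet know that $H$ is quasiconvex, so a ray to $\Lambda$ might stray far from the orbit $Ho$. The next lemma deals with this.

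\begin{lemma}\label{l: vanishing}
Let $c\in\ell^2(S)$ be orthogonal to $W$, and let $F(z)=\langle c,b(z)\rangle$. Then $F$ is bounded, and tends to zero along every geodesic ray that ends in $\Lambda$.
\end{lemma}
\begin{proof}
By hypothesis $F$ vanishes on $Ho$, and $\nabla F(e)=\langle c,b_e\rangle$. Let $D$ denote distance to $Ho$. The edges $h^{-1}e$ are distinct, and are all at distance at least $D(e)-D(x_i)$ from $x_i$. Since
\[
\|b_e\|^2=\sum_{i=1}^n\sum_{h\in H}\nabla f_{x_i}(h^{-1}e)^2,
\]
Lemma \ref{l: functions}(1) shows that the vectors $b_e$ are bounded, and that
\begin{equation}\label{e: deep}
|\nabla F(e)|\leq B\,2^{-\alpha D(e)/2}
\end{equation}
for some constant $B$, which may depend on $S$ and $c$. Following a shortest path to $Ho$, we see that $F$ is bounded.

Each coordinate of $b_e$ tends to zero as $e$ tends to infinity, so $b_e$ tends to zero weakly. Let $\gamma$ be a ray from a vertex $x$ to a point $\eta\in\Lambda$. Then
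\[
\epsilon(t)=\sup\{|\nabla F(e)|\mid|e-x|\geq t\}
\]
tends to zero as $t\to\infty$.

Call a vertex $z$ \emph{shallow} if $D(z)\leq|z-x|/2$. A shortest path from such a vertex to $Ho$ stays at distance at least $|z-x|/2$ from $x$. Hence
\[
|F(z)|\leq\sum_{k\geq0}\min\bigl\{B\,2^{-\alpha k/2},\ \epsilon(|z-x|/2)\bigr\}.
\]
So $F(z)\to0$ as $z$ tends to infinity through shallow vertices.

Now let $t$ be large. Because $\eta$ is a limit point, some geodesic from $x$ to a point $ho$ has its vertex $z'$ at time $t$ within $\delta$ of $\gamma(t)$. Thus
\[
|F(\gamma(t))-F(z')|\leq\delta\,\epsilon(t-\delta).
\]
Let $z''$ be the first shallow vertex on this geodesic at or after $z'$, which exists since $ho$ is shallow. By \eqref{e: deep},
\[
|F(z')-F(z'')|\leq\sum_{k\geq t}B\,2^{-\alpha k/4}.
\]
Both bounds tend to zero as $t\to\infty$. So does $F(z'')$, since $z''$ is shallow and $|z''-x|\geq t$.
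\end{proof}

\begin{proof}[Proof of Theorem \ref{t: lower bound}]
By \eqref{e: pairing} and \eqref{e: transport},
\[
n=\sum_{e\in E_0}\langle t_e,b_e\rangle
=\sum_{e\in E_0}\langle t_e,Pb_e\rangle+\sum_{e\in E_0}\langle t_e,(1-P)b_e\rangle.
\]
By \eqref{e: columns}, these sums converge absolutely, even when expanded in coordinates. Since $P$ commutes with $H$, we may apply \eqref{e: transport} to the last sum, which becomes
\[
\sum_{i=1}^n\sum_{e\in E}\theta_{x_i}(e)\nabla F_i(e),\qquad\text{where }F_i(z)=\langle(1-P)\mathbf{1}_{x_i},b(z)\rangle.
\]
This vanishes, by \eqref{e: telescope}, Lemma \ref{l: vanishing} and bounded convergence. The Cauchy--Schwarz inequality and \eqref{e: columns} now give
\begin{equation}\label{e: large}
n/C_1\leq\sum_{e\in E_0}\omega(e)\|Pb_e\|^2.
\end{equation}

It remains to bound the right-hand side. Choose an integer $s=O(1)$ with $2C_12^{-\alpha s/2}\leq1/(2C_1)$. Write $b_e=b'_e+b''_e$, where $b'_e$ retains the coordinates $x$ with $|e-x|<s$. By \eqref{e: energy} and \eqref{e: transport},
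\[
\sum_{e\in E_0}\omega(e)\|b''_e\|^2\leq C_12^{-\alpha s/2}n.
\]
The matrix $(b'_e(x))$, indexed by $E\times S$, has entries of absolute value at most one. It has at most $N$ non-zero entries in each row and each column, where $N$ depends only on $s$ and $\Delta$. Its operator norm is therefore at most $N$. Also, $\omega(e)\leq2^{\alpha s/2}$ whenever $b'_e\neq0$. So \eqref{e: transport} and \eqref{e: dimension} give
\[
\sum_{e\in E_0}\omega(e)\|Pb'_e\|^2
\leq2^{\alpha s/2}\sum_{i=1}^n\sum_{e\in E}\langle b'_e,P\mathbf{1}_{x_i}\rangle^2
\leq2^{\alpha s/2}N^2m.
\]
Substituting $\|Pb_e\|^2\leq2\|Pb'_e\|^2+2\|b''_e\|^2$ into \eqref{e: large}, we obtain
\[
n/C_1\leq2^{1+\alpha s/2}N^2m+n/(2C_1),
\]
and so $n\lesssim m$.
\end{proof}

\section{Quasiconvexity and splittings}

We can now prove the theorems stated at the beginning of the paper.

\begin{proof}[Proof of Theorem \ref{t: limit set}]
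Elementary subgroups are quasiconvex, so assume that $H$ is non-elementary, and let $Y$ be its hull. By Lemma \ref{l: hull}, $Y$ is branching for some $L$. Its boundary is $\Lambda H$, so the hypothesis supplies the metric $d$, and every vertex of $Y$ lies in $Z(\Lambda H)$. By Theorem \ref{t: lower bound}, $H$ acts cocompactly on $Y$. As $Y$ is quasiconvex, so is $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t: main}]
Passing to a subset does not increase conformal dimension, so the first assertion follows from Theorem \ref{t: limit set}. The two inequalities are Lemma \ref{l: upper bound} and Theorem \ref{t: lower bound}, applied to the Cayley graph of $\Gamma$.
\end{proof}

To find splittings we need a map onto $\Z$. The vanishing of the second $\ell^2$-Betti number in the next proof is a special case of \cite{bourdon16}. We include the short argument for completeness.

\begin{lemma}\label{l: indicable}
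Let $\Gamma$ be a non-trivial, torsion-free hyperbolic group with $\Cdim\partial\Gamma<2$. Then $\Gamma$ surjects onto $\Z$.
\end{lemma}
\begin{proof}
We may assume that $\Gamma$ is non-elementary. Let $\mathcal{R}$ be a Rips complex with large parameter. Bestvina and Mess \cite{bm} proved that $\mathcal{R}\cup\partial\Gamma$ is a compact absolute retract, so that the connecting map
\[
\check{H}^1(\partial\Gamma;\Z)\to H^2_c(\mathcal{R};\Z)=H^2(\Gamma;\Z\Gamma)
\]
is an isomorphism. They also proved that the cohomological dimension of $\Gamma$ is $\dim\partial\Gamma+1$. Topological dimension is at most Assouad dimension, so $\Gamma$ has cohomological dimension at most two.

Apply Section \ref{s: functions} to the Cayley graph, with $\Lambda=\partial\Gamma$. Lemma \ref{l: squares}, with $x=o$ and $M$ large, shows that $\sum_zr(z)^2<\infty$. Every class in $\check{H}^1(\partial\Gamma;\Z)$ is represented by a map $u:\partial\Gamma\to\R/\Z$, and after a small perturbation $u$ is Lipschitz for $d$. Define a real 1-cochain $\tau$ on $\mathcal{R}$ by assigning to the edge from $z$ to $z'$ a lift of $u(\xi_{z'})-u(\xi_z)$ of least absolute value. By \eqref{e: adjacent}, $\tau$ is square-summable.

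Outside a finite subcomplex, the assignment $z\mapsto u(\xi_z)$ extends affinely over simplices to give a continuous extension of $u$. The coboundary of $\tau$ is the obstruction cocycle for extending over the rest of $\mathcal{R}$. Up to sign, it therefore represents the image of $[u]$ under the connecting map. Hence $H^2(\Gamma;\Z\Gamma)\to H^2(\Gamma;\ell^2\Gamma)$ is the zero map.

Now compute with a resolution of length two by finitely generated projective modules. Every 2-cochain is a cocycle, and the cochains with values in $\Z\Gamma$ span a dense subspace of those with values in $\ell^2\Gamma$. So the coboundaries are dense, and $b_2^{(2)}(\Gamma)=0$. By the Euler--Poincar\'e formula for $\ell^2$-Betti numbers \cite{lueck},
\[
1-b_1(\Gamma)+b_2(\Gamma)=\chi(\Gamma)=-b_1^{(2)}(\Gamma)\leq0.
\]
Thus $b_1(\Gamma)\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t: one-ended}]
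Let $H$ be a non-trivial finitely generated subgroup. By Theorem \ref{t: limit set} it is quasiconvex. So it is hyperbolic, and its boundary is quasisymmetric to $\Lambda H$. By Lemma \ref{l: indicable}, $H$ surjects onto $\Z$. Bieri and Strebel proved that a finitely presented group that surjects onto $\Z$ is an HNN extension whose vertex and edge groups are finitely generated subgroups of the kernel \cite{bs}. These subgroups are quasiconvex, by Theorem \ref{t: limit set} again.

Now suppose that $\Gamma$ is one-ended, and let $V$ be the vertex group of such a splitting of $\Gamma$. If $V$ is not free then, by the theorems of Grushko and Stallings, it has a finitely generated, one-ended free factor. This is quasiconvex and has infinite index, as required.

If $V$ is free then $\Gamma$ has a quasiconvex hierarchy. Wise proved that a hyperbolic group with such a hierarchy has a finite-index subgroup $\Gamma_0$ which is the fundamental group of a compact special cube complex \cite[Theorem 13.3]{wise}. By \cite[Theorem A]{wilton24}, a cubulated hyperbolic group is free, is a surface group, or has a one-ended quasiconvex subgroup of infinite index. As $\Gamma_0$ is one-ended, it is not free. If it has such a subgroup then so does $\Gamma$. Finally, if $\Gamma_0$ is a surface group then so is the torsion-free group $\Gamma$ \cite{em}.
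\end{proof}

\end{document}
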